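\documentclass[reqno]{amsart}

\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks[2]

\title{The positive approximation problem for Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Banach lattice with the approximation property that fails
the positive approximation property. This answers a long-standing
question. The lattice has an unconditional basis and the uniform
approximation property, and it carries a positive nuclear operator of
trace \(-1\).
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

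Let \(X\) be a real Banach lattice. It has the \emph{approximation
property} (AP) if, for every compact \(C\subset X\) and every
\(\eta>0\), some finite-rank operator \(T\colon X\to X\) satisfies
\begin{equation}\label{eq:ap}
 \sup_{x\in C}\|Tx-x\|\le\eta .
\end{equation}
It has the \emph{positive approximation property} (PAP) if \(T\) can
always be chosen positive \cite{nielsen}. The \emph{\(\lambda\)-uniform
approximation property} (\(\lambda\)-UAP) of Pe{\l}czy\'nski and
Rosenthal \cite{pr} is a strong form of the AP. It asks for a function
\(k\) such that every finite-dimensional \(E\subset X\) admits an
operator \(T\) on \(X\) with
\begin{equation}\label{eq:uap}
 T|_E=I_E,\qquad \|T\|\le\lambda,\qquad \rank T\le k(\dim E).
\end{equation}

On the classical lattices the natural approximating operators are
positive. They come from conditional expectations on \(L^p(\mu)\),
partitions of unity on \(C(K)\), and coordinate projections on sequence
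spaces. In 1976, three years after Enflo's counterexample \cite{enflo},
Szankowski constructed a Banach lattice without the AP \cite{sz76},
\cite[Sec.~1.g]{lt2}. His lattice fails both properties and so does not
separate them. In 1988 Nielsen gave characterizations of the PAP and of
its bounded version \cite{nielsen}. Casazza's survey of 2001 records
the question that remained \cite[Problem~2.18]{casazza}:
\begin{quote}
Does every Banach lattice with the AP have the PAP?
\end{quote}
Lissitsin and Oja \cite{lo} and Blanco \cite{blanco} studied the PAP
further. We know of no earlier answer, even when the AP is replaced by
the existence of a basis or by the UAP. Theorem~\ref{thm:main} gives a
negative answer under both of these hypotheses at once.

Our starting point is the proof by Huang and Xu \cite{hx} that the
Schatten class \(S_p\) fails the UAP for \(p\ne2\). Building on
Szankowski \cite{sz81}, they attach tensors \(\beta_n\) of trace one
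to finer and finer partitions. To estimate the nuclear norm of a
difference of consecutive tensors, they write the new label as a word
of \(t\) digits and refine one digit at a time. Each digit is handled
by transversal partitions made from lines in a finite plane
\cite[Secs.~2.2 and~2.4]{hx}. The resulting bound is a sum of \(t\)
small terms.

We use the same telescoping scheme, with one change that is available
only for positive operators. If the digits form an error-correcting
code, then the difference of consecutive tensors is \emph{dominated}
by a constant multiple of an \emph{average} of \(t\) small terms. Thus
the factor \(t\) disappears for positive operators. We make each term
small enough for the averages to be summable, but much larger than
\(1/t\). This leaves room for finite-rank operators that are not
positive.

\begin{theorem}\label{thm:main}
For every \(\varepsilon>0\) there is a separable Banach lattice \(X\)
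with the following properties.
\begin{enumerate}
\item[(i)] \(X\) fails the PAP. More precisely, there are a compact
\(C\subset X\) and \(\eta>0\) such that no positive compact operator
satisfies \eqref{eq:ap}, and some positive nuclear operator on \(X\)
has trace \(-1\).
\item[(ii)] \(X\) has the \(\lambda\)-UAP for every \(\lambda>1\).
\item[(iii)] \(X\) is \((1+\varepsilon)\)-isomorphic to a Banach space
with a \(1\)-unconditional basis.
\item[(iv)] \(X\) is \(2\)-convex and \(q\)-concave for every \(q>2\).
In particular, \(X\) is superreflexive.
\end{enumerate}
\end{theorem}

The trace in (i) is well defined because \(X\) has the AP
\cite[Thm.~1.e.4]{lt1}. By (iii), two lattices can be almost isometric
as Banach spaces while only one of them has the PAP. The exponents in
(iv) are optimal, since a \(2\)-convex and \(2\)-concave lattice is
lattice isomorphic to some \(L^2(\mu)\) \cite[Secs.~1.b and~1.d]{lt2}.

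Section~\ref{sec:proof} contains the proof. The closest earlier
construction is Szankowski's lattice \cite{sz76}, which also combines
transversal partitions with mixed norms. The digits in
\eqref{eq:digits} come from the Gilbert--Varshamov random coding
argument. Exponents tending to the Hilbertian one were used to obtain
approximation properties by Johnson \cite{johnson}, and the determinant
argument for \eqref{eq:norming} follows Lewis \cite{lewis}. The
operators \eqref{eq:Q} and the isometry \eqref{eq:J} are quantitative
versions of those in Arveson's proof \cite{arveson} of Voiculescu's
theorem \cite{voiculescu}. The isomorphism \eqref{eq:U} is an instance
of Pe{\l}czy\'nski's decomposition method \cite{pel}.
Section~\ref{sec:applications} gives consequences for regular norms,
for positive operators of bounded rank, for Fremlin's tensor product
and for spaces with a symmetric basis.

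\section{Proof of Theorem~\ref*{thm:main}}\label{sec:proof}

\subsection{Finite-field partitions and redundant digits}\label{sec:fields}

Fix a power of two \(g_0\ge2^{20}\) with
\((1+1/g_0)^2\le1+\varepsilon\). For \(n\ge0\) put
\begin{equation}\label{eq:parameters}
 g_{n+1}=g_n^{12},\qquad t_n=g_n^8,\qquad m_n=2^{t_n/128},\qquad
 R_n=g_n^6,\qquad r_{n+1}=g_n^7 .
\end{equation}
Let \(G_n=\mathbb F_{m_n}^2\), regarded as an additive group, and let
\(\Omega_n=G_0\times\dots\times G_n\) and \(\Omega=\prod_{n\ge0}G_n\).
The set \(\Omega_{-1}\) is a single point. Put \(\Gamma_0=1\) and, for
\(n\ge1\),
\[
 \Gamma_n=\prod_{\ell=1}^n(1+g_\ell^2t_\ell),\qquad
 \eta_n=m_{n-1}^{-1/(2r_n)},\qquad
 D_n=2|\Omega_{n-1}|(t_n+1)^{R_n},\qquad
 \sigma_n=\sum_{\ell>n}\frac1{r_\ell}.
\]
For \(n\ge1\) these numbers satisfy
\begin{equation}\label{eq:numbers}
 \Gamma_{n-1}\le g_n,\quad \Gamma_n\eta_n\le g_n^{-1},\quad
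 \log_2D_n\le10g_n^6\log_2g_n,\quad D_n\le m_n^{1/2},\quad
 \sigma_n\le2g_n^{-7}.
\end{equation}
The first inequality follows by induction from
\(1+g_n^{10}\le g_n^{11}\). For the second, note that
\(\eta_n=2^{-g_{n-1}/256}\), that \(\Gamma_ng_n\le g_{n-1}^{156}\), and
that \(156\log_2g\le g/256\) for \(g\ge2^{20}\). The third follows from
\(\log_2|\Omega_{n-1}|\le t_{n-1}\le g_n\), and it implies the fourth.
The last is immediate from \eqref{eq:parameters}.

Fix \(n\ge1\). Since \(t_n=g_{n-1}^{96}\le m_{n-1}\), we can choose
distinct slopes \(\lambda_1,\dots,\lambda_{t_n}\in\mathbb F_{m_{n-1}}\).
Let \(\mathcal A_{n,j}\) be the partition of \(\Omega_{n-1}\) into the sets
\[
 \{a\}\times\{(x,\lambda_jx+y):x\in\mathbb F_{m_{n-1}}\},
 \qquad a\in\Omega_{n-2},\quad y\in\mathbb F_{m_{n-1}} .
\]
Lines of different slopes have exactly one common point. Hence
\begin{equation}\label{eq:incidence}
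 |A|=m_{n-1},\qquad |A\cap A'|\le1
 \qquad(A\in\mathcal A_{n,j},\ A'\in\mathcal A_{n,j'},\ j\ne j').
\end{equation}

Next choose \(t_n\) independent, uniformly distributed
\(\mathbb F_2\)-affine maps \(G_n\to\mathbb F_2\), and let
\(H_{n,1},\dots,H_{n,t_n}\) be their zero sets. For \(x\ne y\), the
event \(x\in H_{n,j}\),\ \(y\notin H_{n,j}\) has probability \(1/4\). By
Hoeffding's inequality \cite{hoeffding}, it occurs for fewer than
\(t_n/8\) indices with probability at most \(e^{-t_n/32}\). There are
fewer than \(m_n^4=2^{t_n/32}\) ordered pairs \((x,y)\). We may
therefore fix the sets so that
\begin{equation}\label{eq:digits}
 \#\{j:x\in H_{n,j},\ y\notin H_{n,j}\}\ge t_n/8
 \qquad(x,y\in G_n,\ x\ne y).
\end{equation}
Each function \(2\one_{H_{n,j}}-1\) is a character of \(G_n\) up to sign.

\subsection{Product weights and the lattice}\label{sec:lattice}

Let \(\Sigma_0\) be the disjoint union of the sets
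\(\{i\}\times\Omega_N\) over \(i,N\ge1\), and put
\(\Sigma=\Omega\sqcup\Sigma_0\). Let \(\mu\) be the measure that
restricts to the uniform probability on \(\Omega\) and on each
\(\{i\}\times\Omega_N\). Every point of \(\Sigma\) carries a finite or
infinite word \((\omega_0,\omega_1,\dots)\).

We identify \(A\subset\Omega_{n-1}\) with the set of points whose word
begins with an element of \(A\). Let \(h_{n,j}\) be the indicator of the
set of points whose word has a letter \(\omega_n\) and satisfies
\(\omega_n\in H_{n,j}\). Let \(\mathfrak A_n\) be the algebra of functions
that depend only on the word cut off after \(\omega_{n-1}\), shorter
words being kept whole. Then \(\dim\mathfrak A_n\le2|\Omega_{n-1}|\).

A \emph{system of coefficients} is a family of functions
\begin{equation}\label{eq:coefficients}
 c_{n,j}=\sum_{A\in\mathcal A_{n,j}}c_{n,j,A}\one_A,\qquad
 c_{n,j,A}\ge0,\qquad \sum_{A\in\mathcal A_{n,j}}c_{n,j,A}^{\,r_n}\le1,
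\end{equation}
indexed by \(n\ge1\) and \(1\le j\le t_n\), of which only finitely many
are nonzero. It determines the weights
\begin{equation}\label{eq:weights}
 w_n=1+g_n^2\sum_{j=1}^{t_n}c_{n,j}h_{n,j},\qquad
 w_{\le n}=w_1\cdots w_n,\qquad w=\prod_{n\ge1}w_n .
\end{equation}
We have \(0\le c_{n,j}\le1\), so \(1\le w_{\le n}\le\Gamma_n\). Let
\(\mathcal W\) be the set of all such \(w\). Let \(\mathcal W_{>n}\)
consist of those given by systems that vanish at the levels
\(1,\dots,n\). Define
\begin{equation}\label{eq:norm}
 \|\phi\|_w^2=\int_\Sigma\phi^2w\,d\mu,\qquad
 \|\phi\|=\sup_{w\in\mathcal W}\|\phi\|_w,\qquad
 X=\{\phi\in L^2(\mu):\|\phi\|<\infty\}.
\end{equation}
Then \(\|\phi\|\ge\|\phi\|_2\), and Fatou's lemma shows that \(X\) is a
Banach lattice. Let \(Y\) and \(Z\) be the bands of functions supported
on \(\Omega\) and on \(\Sigma_0\), respectively.

It will be useful to write \(w\) as a sum of squares. Put \(v_{n,0}=1\)
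and \(v_{n,j}=g_nc_{n,j}^{1/2}h_{n,j}\) for \(1\le j\le t_n\). For a
finitely supported sequence \(\alpha=(\alpha_n)_{n\ge1}\) with
\(0\le\alpha_n\le t_n\), put \(v_\alpha=\prod_nv_{n,\alpha_n}\). Let
\(\lev\alpha\) be the largest \(n\) with \(\alpha_n\ne0\), and
\(\lev0=0\). Expanding \eqref{eq:weights} gives
\begin{equation}\label{eq:squares}
 w=\sum_\alpha v_\alpha^2,\qquad
 w_{\le n}=\sum_{\lev\alpha\le n}v_\alpha^2,\qquad
 \sum_{\lev\alpha\le n}\|v_\alpha\|_\infty^2\le\Gamma_n .
\end{equation}

We say that \(\phi\in L^2(\Omega)\) is \emph{spread at level \(n\) with
bound \(b\)} if
\begin{equation}\label{eq:spread}
 \int\phi^2\,d\mu\le b,\qquad
 \int_A\phi^2h_{n,j}\,d\mu\le m_{n-1}^{-1/2}\,b
 \qquad(1\le j\le t_n,\ A\in\mathcal A_{n,j}).
\end{equation}
In that case fix \(j\), put \(b_A=\int_A\phi^2h_{n,j}\,d\mu\), and let
\(r_n'\) be the exponent conjugate to \(r_n\). H\"older's inequality and
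\eqref{eq:coefficients} give
\begin{equation}\label{eq:holder}
 \int\phi^2c_{n,j}h_{n,j}\,d\mu
 \le\Bigl(\sum_Ab_A^{r_n'}\Bigr)^{1/r_n'}
 \le\Bigl(\max_Ab_A\Bigr)^{1/r_n}\Bigl(\sum_Ab_A\Bigr)^{1/r_n'}
 \le\eta_nb .
\end{equation}
Suppose that \(\phi\) is spread with bound \(b\) at every level
\(\ell\ge n\). Since
\(w=w_{\le n-1}+\sum_{\ell\ge n}w_{\le\ell-1}(w_\ell-1)\), we obtain
from \eqref{eq:holder} and \eqref{eq:numbers} that
\begin{equation}\label{eq:spread-norm}
 \|\phi\|^2\le\Gamma_{n-1}b+\sum_{\ell\ge n}\Gamma_{\ell-1}g_\ell^2t_\ell\eta_\ell\,b
 \le\Bigl(\Gamma_{n-1}+\sum_{\ell\ge n}g_\ell^{-1}\Bigr)b
 \le(\Gamma_{n-1}+1)\,b .
\end{equation}
By \eqref{eq:incidence}, the blocks have measure
\begin{equation}\label{eq:block-measure}
 \mu(A\cap\Omega)=\frac{m_{n-1}}{|\Omega_{n-1}|}
 =\frac1{|\Omega_{n-2}|\,m_{n-1}}\qquad(A\in\mathcal A_{n,j}).
\end{equation}
Thus \(\one_\Omega\) is spread at every level with bound \(1\), and
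\(\|\one_\Omega\|\le\sqrt2\).

\subsection{Concavity and norming weights}\label{sec:concavity}

Let \(\rho^{(1)},\dots,\rho^{(k)}\in\mathcal W_{>n}\), and let
\(\theta_i\ge0\) satisfy \(\sum_i\theta_i\le1\). Then there is
\(\rho\in\mathcal W_{>n}\) with
\begin{equation}\label{eq:max}
 \rho\ge\theta_i^{\sigma_n}\rho^{(i)}\qquad(1\le i\le k).
\end{equation}
Indeed, take
\(c_{\ell,j,A}=\max_i\theta_i^{1/r_\ell}c^{(i)}_{\ell,j,A}\). These
numbers satisfy \eqref{eq:coefficients}, and they give
\(\rho_\ell\ge\theta_i^{1/r_\ell}\rho^{(i)}_\ell\). Multiplying over
\(\ell>n\) proves \eqref{eq:max}.

Put \(\|\phi\|_{>n}=\sup_{\rho\in\mathcal W_{>n}}\|\phi\|_\rho\), so that
\(\|\phi\|_{>n}\le\|\phi\|\le\Gamma_n^{1/2}\|\phi\|_{>n}\). For disjoint
\(\phi_1,\dots,\phi_k\), \eqref{eq:max} gives
\(\|\sum_i\phi_i\|_{>n}^2\ge\sum_i\theta_i^{\sigma_n}\|\phi_i\|_{>n}^2\).
Optimizing over \(\theta\) yields
\begin{equation}\label{eq:lower}
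 \Bigl(\sum_i\|\phi_i\|^{q_n}\Bigr)^{1/q_n}
 \le\Gamma_n^{1/2}\Bigl\|\sum_i\phi_i\Bigr\|,
 \qquad q_n=\frac2{1-\sigma_n}.
\end{equation}
A lower \(q_n\)-estimate implies \(q\)-concavity for all \(q>q_n\)
\cite[Thm.~1.f.7]{lt2}, and \(q_n\to2\). The \(2\)-convexity of \(X\) is
clear from \eqref{eq:norm}. A \(2\)-convex lattice with finite concavity
is superreflexive \cite[Sec.~1.f]{lt2}. This proves (iv).

Let \(\phi\in Z\), and let the finite sets \(F_k\) increase to
\(\Sigma_0\). The sequence \((\phi\one_{F_k})\) is Cauchy. Otherwise
\(\phi\) would have infinitely many disjoint pieces with norms bounded
below, contrary to \eqref{eq:lower}. Each point of \(\Sigma_0\) is
affected by finitely many levels, so its indicator belongs to \(Z\).
These indicators therefore form a \(1\)-unconditional basis of \(Z\).

We also need a single weight that nearly norms a given subspace. Let
\(F\subset X\) have dimension \(D\ge1\), and let \(\xi>0\). We claim that
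some \(\rho\in\mathcal W_{>n}\) satisfies
\begin{equation}\label{eq:norming}
 \|\phi\|_{\rho'}^2\le(1+\xi)(eD)^{\sigma_n}\|\phi\|_\rho^2
 \qquad(\phi\in F,\ \rho'\in\mathcal W_{>n}).
\end{equation}
Let \(M(\rho)\) be the Gram matrix, in \(L^2(\rho\,d\mu)\), of a fixed
basis of \(F\). These matrices are positive definite and uniformly
bounded. Choose \(\rho\) with
\((1+\xi)\det M(\rho)\ge\sup_{\mathcal W_{>n}}\det M\). For \(D=1\) this
already gives \eqref{eq:norming}.

For \(D\ge2\), fix \(\rho'\) and \(0\ne\phi\in F\). By \eqref{eq:max},
some \(\tilde\rho\in\mathcal W_{>n}\) dominates both
\((1-1/D)^{\sigma_n}\rho\) and \(D^{-\sigma_n}\rho'\). All eigenvalues of
\(M(\tilde\rho)\) relative to \(M(\rho)\) are then at least
\((1-1/D)^{\sigma_n}\), and the largest is at least
\(D^{-\sigma_n}\|\phi\|_{\rho'}^2/\|\phi\|_\rho^2\). Their product is at
most \(1+\xi\). Since \((1-1/D)^{D-1}\ge1/e\), \eqref{eq:norming} follows.

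\subsection{Smoothed projections and uniform approximation}\label{sec:uap}

Fix \(n\ge1\), write \(R=R_n\), and let \(E\subset X\) be nonzero and
finite dimensional. Define
\begin{equation}\label{eq:chain}
 E_0=\operatorname{span}(\mathfrak A_nE),\qquad
 E_{i+1}=E_i+\sum_{j=1}^{t_n}h_{n,j}E_i .
\end{equation}
These subspaces of \(X\) are invariant under \(\mathfrak A_n\), and
\(\dim E_R\le D_n\dim E\).

Fix \(\rho\in\mathcal W\), and let \(P_i\) be the orthogonal projection of
\(L^2(\rho\,d\mu)\) onto \(E_i\). Put \(p_0=P_0\), \(p_i=P_i-P_{i-1}\) for
\(0<i<R\), and \(p_R=I-P_{R-1}\). Let \(f\colon[0,1]\to[0,1]\) be
\(2\)-Lipschitz with \(f(0)=1\) and \(f(1)=0\), and set
\begin{equation}\label{eq:Q}
 Q=\sum_{i=0}^Rf(i/R)\,p_i .
\end{equation}
Then \(Q\) is a self-adjoint contraction on \(L^2(\rho\,d\mu)\). It fixes
\(E_0\), has range in \(E_{R-1}\), and commutes with \(\mathfrak A_n\).

Let \(h=h_{n,j}\). Multiplication by \(h\) is a self-adjoint contraction
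that maps \(E_i\) into \(E_{i+1}\). Hence \(p_{i'}hp_i=0\) for
\(|i-i'|\ge2\), and
\[
 Qh-hQ=\sum_{i=0}^{R-1}\Bigl(f\bigl(\tfrac{i+1}R\bigr)-f\bigl(\tfrac iR\bigr)\Bigr)
        (p_{i+1}hp_i-p_ihp_{i+1}).
\]
The operators \(p_{i+1}hp_i\) have orthogonal initial spaces and
orthogonal ranges, as do their adjoints. It follows that
\(\|[h,Q]\|\le4/R\).

If \(\lev\alpha<n\), then \(v_\alpha\in\mathfrak A_n\) commutes with \(Q\).
If \(\lev\alpha=n\), then \(v_\alpha=v_{\alpha'}g_nc_{n,j}^{1/2}h_{n,j}\)
with \(\lev\alpha'<n\) and \(c_{n,j}^{1/2}\in\mathfrak A_n\). By
\eqref{eq:squares} and \eqref{eq:numbers}, every system of coefficients
therefore satisfies
\begin{equation}\label{eq:commutator}
 \sum_{\lev\alpha\le n}\|[v_\alpha,Q]\|^2
 \le\Gamma_{n-1}t_ng_n^2\,\frac{16}{R_n^2}\le\frac{16}{g_n},
\end{equation}
where the operator norms are taken on \(L^2(\rho\,d\mu)\).

We now prove (ii). The spaces in \eqref{eq:chain} do not depend on
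\(\rho\). We may thus choose \(\rho\in\mathcal W_{>n}\) to satisfy
\eqref{eq:norming} for \(F=E_R\), and then define \(Q\) with
\(f(x)=1-x\). Put \(\kappa=(1+\xi)(eD_n\dim E)^{\sigma_n}\).

Let \(\phi\in X\) and write a given \(w\in\mathcal W\) as
\(w_{\le n}\rho'\) with \(\rho'\in\mathcal W_{>n}\). For \(\lev\alpha\le n\)
the function \(v_\alpha Q\phi\) belongs to \(E_R\). By \eqref{eq:squares},
\eqref{eq:norming} and \eqref{eq:commutator},
\begin{align*}
 \|Q\phi\|_w
 &=\Bigl(\sum_{\lev\alpha\le n}\|v_\alpha Q\phi\|_{\rho'}^2\Bigr)^{1/2}
 \le\kappa^{1/2}\Bigl(\sum_{\lev\alpha\le n}\|v_\alpha Q\phi\|_\rho^2\Bigr)^{1/2}\\
 &\le\kappa^{1/2}\bigl(\|\phi\|_{w_{\le n}\rho}+4g_n^{-1/2}\|\phi\|_\rho\bigr)
 \le\kappa^{1/2}(1+4g_n^{-1/2})\|\phi\| .
\end{align*}
The last step uses \(w_{\le n}\rho\in\mathcal W\). By \eqref{eq:numbers},
\(\sigma_n\to0\) and \(\sigma_n\log D_n\to0\). Given \(\lambda>1\), we can
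therefore choose \(\xi\) and \(n\), depending only on \(\lambda\) and
\(\dim E\), so that \(\|Q\|_{X\to X}\le\lambda\). Since \(Q\) fixes \(E\)
and \(\rank Q\le D_n\dim E\), this is \eqref{eq:uap}.

\subsection{The unconditional basis}\label{sec:basis}

Operator norms in this subsection refer to unweighted \(L^2\)-spaces
unless stated otherwise. We regard \(L^2(\Omega_N)\) as a subspace of
\(L^2(\Omega)\).

Apply \eqref{eq:chain} and \eqref{eq:Q} at level \(n\), with
\(E=\mathbb R\one_\Omega\) and \(\rho=1\). Let \(C_n\) and \(B_n\) be the
operators on \(L^2(\Omega)\) obtained from \(f(x)=\cos(\pi x/2)\) and
\(f(x)=1-\sin(\pi x/2)\), respectively. Put \(B_0=0\). Here
\(E_0=L^2(\Omega_{n-1})\), and every \(E_i\subset L^2(\Omega_n)\) is
spanned by characters of \(\Omega\). Thus \(B_n\) and \(C_n\) are diagonal
in the basis of characters.

For \(N\ge1\) set \(\Delta_N=C_N-B_{N-1}\). Given a character \(\chi\),
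let \(n\ge1\) be least with \(\chi\in L^2(\Omega_n)\). The operators
\(B_\ell,C_\ell\) annihilate \(\chi\) for \(\ell<n\) and fix it for
\(\ell>n\). Hence, for some \(x\in[0,1]\),
\[
 \Delta_n\chi=\cos(\pi x/2)\chi,\qquad
 \Delta_{n+1}\chi=\sin(\pi x/2)\chi,\qquad
 \Delta_N\chi=0\quad(N\ne n,n+1).
\]
Consequently
\begin{equation}\label{eq:J}
 J\colon L^2(\Omega)\to\mathcal H:=\bigoplus_{N\ge1}L^2(\Omega_N),
 \qquad J\phi=(\Delta_N\phi)_{N\ge1},
\end{equation}
is an isometry. We have
\(L^2(\Sigma_0)=\mathcal H\oplus\mathcal H\oplus\cdots\), and each
\(v_\alpha\) acts in the same way on every copy of \(\mathcal H\). On the
summand \(L^2(\Omega_N)\) it acts as it does on \(L^2(\Omega)\) when
\(\lev\alpha\le N\), and it is zero when \(\lev\alpha>N\).

For an operator \(S\) between any two of these spaces or their direct
sums, define
\[
 \delta(S)=\sup\Bigl(\sum_\alpha\|v_\alpha S-Sv_\alpha\|^2\Bigr)^{1/2},
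\]
the supremum being over all systems of coefficients. Then \(\delta\) is
subadditive, \(\delta(S^*)=\delta(S)\), and
\(\delta(SS')\le\delta(S)\|S'\|+\|S\|\delta(S')\). By \eqref{eq:squares},
\begin{equation}\label{eq:delta}
 \|S\phi\|_w\le\|S\|\,\|\phi\|_w+\delta(S)\|\phi\|_2
 \le\bigl(\|S\|+\delta(S)\bigr)\|\phi\|_w\qquad(w\in\mathcal W).
\end{equation}

We estimate \(\delta(J)\). Let \(Q\in\{B_n,C_n\}\) and \(\|\phi\|_2\le1\).
The range of \(Q\) lies in the span of at most \(D_n\) characters, so
\(\|Q\phi\|_\infty^2\le D_n\le m_n^{1/2}\). By \eqref{eq:block-measure},
\(Q\phi\) is spread with bound \(1\) at every level \(\ell>n\). Now
\eqref{eq:holder} gives \(\|v_{\ell,j}Q\|^2\le g_\ell^2\eta_\ell\) for
\(1\le j\le t_\ell\), and therefore
\begin{equation}\label{eq:high}
 \sum_{\lev\alpha=\ell}\|v_\alpha Q\|^2
 \le\Gamma_{\ell-1}t_\ell g_\ell^2\eta_\ell\le g_\ell^{-1}\qquad(\ell>n).
\end{equation}
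Put \(e_\alpha(Q)=\|[v_\alpha,Q]\|\) if \(\lev\alpha\le n\), and
\(e_\alpha(Q)=2\|v_\alpha Q\|\) if \(\lev\alpha>n\). By
\eqref{eq:commutator} and \eqref{eq:high},
\(\sum_\alpha e_\alpha(Q)^2\le25/g_n\).

The \(N\)th component of \(v_\alpha J-Jv_\alpha\) is
\([v_\alpha,\Delta_N]\) if \(\lev\alpha\le N\), and \(-\Delta_Nv_\alpha\)
otherwise. Since \(\|Qv_\alpha\|=\|v_\alpha Q\|\), its norm is at most
\(e_\alpha(C_N)+e_\alpha(B_{N-1})\) in both cases, where
\(e_\alpha(B_0)=0\). Summing over \(N\) gives
\begin{equation}\label{eq:deltaJ}
 \delta(J)\le10\sum_{N\ge1}g_N^{-1/2}\le11g_1^{-1/2}.
\end{equation}

The orthogonal projection \(\Pi=JJ^*\) on \(\mathcal H\) satisfies
\(\delta(\Pi)\le2\delta(J)\). Define
\(U\colon L^2(\Sigma)\to L^2(\Sigma_0)\) by
\begin{equation}\label{eq:U}
 U(\phi,z_1,z_2,\dots)=
 \bigl(J\phi+(I-\Pi)z_1,\ \Pi z_1+(I-\Pi)z_2,\ \Pi z_2+(I-\Pi)z_3,\ \dots\bigr).
\end{equation}
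This operator is unitary, with inverse
\[
 (z_1,z_2,\dots)\longmapsto
 \bigl(J^*z_1,\ (I-\Pi)z_1+\Pi z_2,\ (I-\Pi)z_2+\Pi z_3,\ \dots\bigr).
\]
The shift of the copies of \(\mathcal H\) commutes with every
\(v_\alpha\). Hence \eqref{eq:deltaJ} gives
\[
 \delta(U^{-1})=\delta(U)\le\delta(J)+2\delta(\Pi)\le55g_0^{-6}\le1/g_0 .
\]
By \eqref{eq:delta}, \(U\) restricts to an isomorphism of \(X\) onto \(Z\)
with \(\|U\|_{X\to Z}\|U^{-1}\|_{Z\to X}\le(1+1/g_0)^2\). Since \(Z\) has a
\(1\)-unconditional basis, this proves (iii) and the separability of \(X\).

\subsection{Positive majorants of the successive differences}\label{sec:majorants}

In this subsection and the next, all sets are intersected with
\(\Omega\), and the norms are again those of \(X\) and \(X^*\). Write
\(\ell_\psi(\phi)=\int\psi\phi\,d\mu\) and
\((\ell_\psi\otimes x)(\phi)=\ell_\psi(\phi)x\), and let \(\nu\) denote the
nuclear norm. Define
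\begin{equation}\label{eq:tensors}
 \beta_n=\sum_{a\in\Omega_n}\ell_{\one_a}\otimes\one_a\quad(n\ge0),\qquad
 \gamma_n=\frac8{t_n}\sum_{j=1}^{t_n}\sum_{A\in\mathcal A_{n,j}}
   \ell_{\one_Ah_{n,j}}\otimes\one_A(1-h_{n,j})\quad(n\ge1).
\end{equation}
The two factors of each term of \(\gamma_n\) have disjoint supports. Thus
\begin{equation}\label{eq:traces}
 \tr\beta_n=1,\qquad \tr\gamma_n=0 .
\end{equation}

Expand \(\beta_{n-1}\), \(\beta_n\) and \(\gamma_n\) in the tensors
\(\ell_{\one_a}\otimes\one_{a'}\) with \(a,a'\in\Omega_n\). The coefficient
in \(\beta_{n-1}-\beta_n\) equals \(1\) if \(a\) and \(a'\) differ in the
last letter only, and it equals \(0\) otherwise. In the first case, for
every \(j\), the words \(a\) and \(a'\) begin in the same block of
\(\mathcal A_{n,j}\). By \eqref{eq:digits}, their coefficient in
\(\gamma_n\) is at least \(1\). Therefore
\begin{equation}\label{eq:domination}
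 0\le\beta_{n-1}-\beta_n\le\gamma_n\qquad\text{coefficientwise}.
\end{equation}

Fix \(j\) and \(A\in\mathcal A_{n,j}\). The weight
\(1+g_n^2\one_Ah_{n,j}\) is the restriction to \(\Omega\) of an element of
\(\mathcal W\). The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:functional}
 \|\ell_{\one_Ah_{n,j}}\|\le g_n^{-1}\mu(A)^{1/2}.
\end{equation}
The vector \(x=\one_A(1-h_{n,j})\) is spread with bound \(\mu(A)\) at
every level \(\ell\ge n\). To see this, check \eqref{eq:spread} in three
cases.
\begin{itemize}
\item At level \(n\) and index \(j\), we have \(xh_{n,j}=0\).
\item At level \(n\) and index \(j'\ne j\), \eqref{eq:incidence} gives
\(\mu(A\cap A')\le\mu(A)/m_{n-1}\) for \(A'\in\mathcal A_{n,j'}\).
\item At level \(\ell>n\), by \eqref{eq:block-measure}, every block has
measure at most \((|\Omega_{n-1}|m_{\ell-1})^{-1}\le\mu(A)/m_{\ell-1}\).
\end{itemize}
By \eqref{eq:spread-norm} and \eqref{eq:numbers},
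\begin{equation}\label{eq:vector}
 \|\one_A(1-h_{n,j})\|\le(g_n+1)^{1/2}\mu(A)^{1/2}.
\end{equation}
For each \(j\) the measures of the blocks add up to \(1\). Hence
\eqref{eq:functional} and \eqref{eq:vector} yield
\begin{equation}\label{eq:nuclear}
 \nu(\gamma_n)\le\frac{8(g_n+1)^{1/2}}{g_n}\le9g_n^{-1/2},
 \qquad \sum_{\ell>n}\nu(\gamma_\ell)\le10g_{n+1}^{-1/2}.
\end{equation}
The number \(t_n\) of digits does not appear in these bounds.

\subsection{The negative trace}\label{sec:trace}

For \(\phi\in X\) we have
\(|\beta_N\phi|\le|\Omega_N|^{-1/2}\|\phi\|_2\one_\Omega\). Thus
\(\|\beta_N\|\to0\), and \(\tr(T\beta_N)\to0\) for every finite-rank \(T\).
Next let \(x_\epsilon=\sum_{a\in\Omega_N}\epsilon_a\one_a\), with
independent uniform signs \(\epsilon_a\). Sign averaging, as in
\cite{sz81,hx}, gives
\begin{equation}\label{eq:signs}
 \beta_N=\mathbb E\,\ell_{x_\epsilon}\otimes x_\epsilon,\qquad
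 \|\ell_{x_\epsilon}\|\le1,\qquad \|x_\epsilon\|\le\sqrt2 .
\end{equation}
So \(\nu(\beta_N)\le\sqrt2\) for all \(N\). By (ii), \(X\) has the AP, and
every compact operator on \(X\) is a norm limit of finite-rank operators
\cite[Thm.~1.e.4]{lt1}. It follows that
\begin{equation}\label{eq:vanishing}
 \lim_{N\to\infty}\tr(T\beta_N)=0\qquad(T\text{ compact}).
\end{equation}

By \eqref{eq:nuclear} and \eqref{eq:traces}, the operator
\[
 V=\sum_{n\ge1}\gamma_n-\beta_0
\]
is nuclear and has trace \(-1\). Since \(\|\beta_N\|\to0\), it is the norm
limit of
\[
 V_N=\sum_{n=1}^N\gamma_n-\beta_0+\beta_N
    =\sum_{n=1}^N\bigl(\gamma_n-(\beta_{n-1}-\beta_n)\bigr).
\]
By \eqref{eq:domination}, each \(V_N\) is a sum of tensors with two
positive factors. Hence \(V\ge0\). For the same reason
\(\tr(TV_N)\ge0\) for every positive \(T\). If \(T\) is also compact, then
\eqref{eq:nuclear} and \eqref{eq:vanishing} give
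\begin{equation}\label{eq:positive-test}
 \tr(TV)=\lim_{N\to\infty}\bigl(\tr(TV_N)-\tr(T\beta_N)\bigr)\ge0 .
\end{equation}

Write \(V=\sum_ix_i^*\otimes x_i\) with \(\sum_i\|x_i^*\|\le1\) and
\(x_i\to0\). The set \(C=\{0,x_1,x_2,\dots\}\) is compact. For every
positive compact \(T\), \eqref{eq:positive-test} yields
\[
 1\le\tr(TV)-\tr V=\sum_ix_i^*(Tx_i-x_i)\le\sup_{x\in C}\|Tx-x\| .
\]
This proves (i), with \(\eta=1/2\), and with it Theorem~\ref{thm:main}.

\section{Applications}\label{sec:applications}

\subsection{The regular norm of approximating operators}

The regular norm of an operator \(T\) is
\(\|T\|_r=\inf\{\|S\|:-S\le T\le S\}\), with \(\inf\emptyset=\infty\). The
obstruction in Theorem~\ref{thm:main} extends from positive operators
to operators of bounded regular norm.

\begin{corollary}\label{cor:regular}
For every \(K>0\) there is a finite set \(F\subset X\) of vectors of norm
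at most \(\sqrt2\) such that every compact operator \(T\) on \(X\) satisfies
\[
 \max_{x\in F}\|Tx-x\|\le\tfrac12\quad\Longrightarrow\quad\|T\|_r\ge K .
\]
\end{corollary}

\begin{proof}
Choose \(n\) with \(g_{n+1}^{1/2}\ge20K\), and let \(F\) consist of the
vectors \(x_\epsilon\) in \eqref{eq:signs} for \(N=n\). The hypothesis on
\(T\) gives \(\tr(T\beta_n)\ge1/2\). If \(-S\le T\le S\), then
\eqref{eq:domination} gives
\(|\tr(T(\beta_{\ell-1}-\beta_\ell))|\le\tr(S\gamma_\ell)\). Summing over
\(\ell>n\) and using \eqref{eq:vanishing} and \eqref{eq:nuclear}, we get
\(1/2\le10g_{n+1}^{-1/2}\|S\|\).
\end{proof}

In particular, if a net of compact operators converges pointwise to
the identity of \(X\), then the regular norms tend to infinity. By
Theorem~\ref{thm:main}(ii), there is such a net whose operator norms
tend to \(1\).

\subsection{The rank of positive operators on a sequence space}

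The band \(Z\) is ordered by a \(1\)-unconditional basis, so it has the
PAP. It is \(1\)-complemented in \(X\), so it has the \(\lambda\)-UAP for
every \(\lambda>1\). The two properties cannot be realized by the same
operators.

\begin{corollary}\label{cor:rank}
For every \(K\ge1\) there is an integer \(d\) such that, for arbitrarily
large \(D\), some \(d\)-dimensional sublattice \(E\subset Z\) has the
following property. For every finite-rank \(T\colon Z\to Z\),
\[
 T\ge0,\qquad \|T\|\le K,\qquad T|_E=I_E
 \quad\Longrightarrow\quad \rank T\ge\frac D{2K}.
\]
\end{corollary}

\begin{proof}
Choose \(n\) with \(g_{n+1}^{1/2}\ge20K\). Put \(d=|\Omega_n|\), and put
\(D=|\Omega_N|\) for any \(N>n\). For \(\ell\le N\), define \(\beta_\ell\) and
\(\gamma_\ell\) by \eqref{eq:tensors}, with \(\{1\}\times\Omega_N\) in place
of \(\Omega\). The weights on this set are the functions
\(w_{\le N}\le w\). Hence \eqref{eq:domination}, \eqref{eq:functional},
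\eqref{eq:vector} and \eqref{eq:nuclear} remain valid.

Let \(E\) be the range of \(\beta_n\). We have \(\beta_N=D^{-1}\pi\), where
\(\pi\) is the band projection onto \(\{1\}\times\Omega_N\). The operator
\(T\pi\) has at most \(\rank T\) nonzero eigenvalues, each of modulus at
most \(K\). Therefore
\[
 1=\tr(T\beta_n)\le\sum_{\ell=n+1}^N\tr(T\gamma_\ell)+\tr(T\beta_N)
 \le\frac12+\frac{K\rank T}D .\qedhere
\]
\end{proof}

\subsection{Fremlin's tensor product}

Fremlin's positive projective norm on \(X^*\otimes X\) is
\(\|z\|_{|\pi|}=\sup|\varphi(z)|\), where \(\varphi\) ranges over the
positive bilinear forms of norm at most one \cite{fremlin}. Denote the
completion by \(X^*\widehat\otimes_{|\pi|}X\). For the ordinary
projective tensor product, the AP makes the canonical map into the
bounded operators injective.

\begin{corollary}\label{cor:fremlin}
The canonical map from \(X^*\widehat\otimes_{|\pi|}X\) to the bounded
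operators on \(X\) is not injective.
\end{corollary}

\begin{proof}
For every \(\varphi\) as above, \eqref{eq:domination},
\eqref{eq:functional} and \eqref{eq:vector} give
\(0\le\varphi(\beta_{n-1}-\beta_n)\le\varphi(\gamma_n)\le9g_n^{-1/2}\).
Thus \((\beta_n)\) converges to some \(z\in X^*\widehat\otimes_{|\pi|}X\).
The duality pairing is a positive bilinear form of norm one, and it
takes the value \(1\) at every \(\beta_n\). Hence \(z\ne0\). The operator
associated with \(z\) is zero because \(\|\beta_n\|\to0\).
\end{proof}

\subsection{Two lattice structures on one Banach space}

\begin{corollary}\label{cor:absorb}
Every Banach lattice \(W\) that contains a complemented subspace
isomorphic to \(Z\) is isomorphic, as a Banach space, to a lattice
without the PAP.
\end{corollary}

\begin{proof}
Write \(W\simeq Z\oplus W'\). By Section~\ref{sec:basis},
\(Z\simeq X\simeq Y\oplus Z\), and so \(W\simeq Y\oplus W\). The PAP passes
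to projection bands and to finite direct sums. Since \(Z\) has it and
\(X\) does not, \(Y\) fails it. Hence the lattice \(Y\oplus W\) fails it too.
\end{proof}

Every space with an unconditional basis is isomorphic to a complemented
subspace of a space with a symmetric basis \cite[Sec.~3.b]{lt1}.
Corollary~\ref{cor:absorb} therefore gives a Banach lattice that has a
symmetric basis as a Banach space and fails the PAP.

\end{document}
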